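\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title[Eyring-Kramers law in infinite volume]{Eyring-Kramers Law in Infinite Volume: Nucleation and Growth for the Underdamped Langevin Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

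\begin{abstract}
In this article, we determine how the metastable phase of the underdamped Langevin field
\[
\partial_t^2u+\gamma\,\partial_tu=\partial_x^2u-U'(u)+\sqrt{2\gamma\eps}\,\xi,\qquad x\in\R,
\]
decays as the temperature $\eps$ tends to zero. Here $U$ is an asymmetric double-well potential and $\xi$ is space-time white noise. It has long been predicted that droplets of the stable phase appear at a rate $\Gamma_\eps$ per unit length given by Langer's formula, which is the extensive form of the Eyring-Kramers law, and that they then fill the line as in the Kolmogorov-Johnson-Mehl-Avrami model. We prove both predictions, with explicit constants, for every friction $\gamma>0$. In particular, on the time scale $\Gamma_\eps^{-1/2}$, a given point is still metastable at time $t$ with probability $\exp(-c_*\Gamma_\eps t^2)+o(1)$, where $c_*$ is the speed of the travelling front.
\end{abstract}

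\maketitle

\section{Introduction}

The \emph{underdamped Langevin field} is the random function $u^\eps(t,x)$, $t\ge0$, $x\in\R$, governed by the stochastic partial differential equation
\begin{equation}\label{eq:spde}
\left\{\begin{aligned}
&\partial_tu^\eps=p^\eps,\\
&\partial_tp^\eps=\partial_x^2u^\eps-U'(u^\eps)-\gamma p^\eps+\sqrt{2\gamma\eps}\,\xi,
\end{aligned}\right.
\end{equation}
with friction $\gamma>0$, temperature $\eps>0$ and space-time white noise $\xi$. Also known as the stochastic damped wave equation, it is the continuum form of an infinite chain of particles, each of which follows the underdamped Langevin dynamics in the potential $U$ and is tied to its neighbors by springs.

Suppose that $U$ has a local minimum at $0$ and a deeper one at $s$, and that the field starts from $0$. This is a standard model of a supercooled phase, or of a false vacuum at positive temperature. An infinite system cannot cross an energy barrier as a whole. The noise instead produces \emph{critical droplets} at random places, and these grow and coalesce. The physical theory of this process rests on two predictions.
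\begin{enumerate}
\item Droplets appear at a rate $\Gamma_\eps$ per unit time and volume given by \emph{Langer's formula} \cite{Langer}; see also \cite{BuL} for one-dimensional fields.
\item The transformed region is a union of cones with Poisson distributed tips. This is the model of \emph{Kolmogorov, Johnson, Mehl and Avrami} \cite{Kol,JM,Avrami}.
\end{enumerate}
Both are in constant use in materials science and cosmology, and both have been examined numerically, see for instance \cite{RRN,PSS,GHSS}. We know of no proof of them for a Langevin dynamics in infinite volume. \textit{The purpose of this article is to derive both from \eqref{eq:spde}, with the exact prefactor and for all values of the friction.}

\subsection{Metastability in finite volume}

For finitely many degrees of freedom, the sharp asymptotics of the transition time is the Eyring-Kramers law. It was proved for reversible elliptic diffusions in \cite{BEGK}, and for non-reversible ones with a Gibbs measure in \cite{LMS,LS}. For the underdamped Langevin process, the small eigenvalues were computed in \cite{HHS,BLM}, and the mean transition time by Lee, Ramil and Seo \cite{LRS}, whose work is our starting point. Their result was carried over to a third-order dynamics in \cite{WZ}.

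For overdamped fields on a bounded domain the law is also known \cite{BG,Barret,BDW}; see \cite{BD} for a recent treatment of infinite-dimensional gradient systems. For wave equations on a bounded domain, the frequency with which a dividing surface is crossed was computed in \cite{NV,BL}. The fraction of these crossings that are actual transitions, in the presence of friction and noise, is posed as an open problem in \cite{BL}.

\subsection{Metastability in infinite volume}

In infinite volume the closest results concern the kinetic Ising model. There the \emph{logarithm} of the relaxation time is known asymptotically \cite{DS,SS,CM}, and a sharp estimate is known for the first nucleation in a large finite box \cite{BHS}. As pointed out in \cite{GMV}, nucleation and growth take place on the same exponential scale, so that the limit law depends on prefactors.

For \eqref{eq:spde} there are further obstacles. The dynamics is irreversible and degenerate, as in \cite{LRS}. The saddle point has a translation zero mode. There is no comparison principle unless $\gamma$ is large. Finally, the fronts have to be followed for exponentially long times, during which large fluctuations repeatedly disturb them. We proceed as follows.
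\begin{enumerate}
\item We compute the nucleation probability on a ring of logarithmic size by counting, with signs, the crossings of a dividing surface. The idea is that of the reactive flux method of chemical physics \cite{Chandler}, by which Langer's formula is derived formally in \cite{GHSS}. We then couple the field to independent copies of this ring.
\item We show that the stable phase invades every bounded state at a positive speed, and that nothing else invades the metastable phase at a positive speed. These facts replace the comparison principle. They come from energy dissipation estimates in the spirit of \cite{GS,Risler}.
\item It follows that a disturbed front recovers in a time linear in the size of the disturbance. Its mean speed is then identified through the deterministic theorem of Gallay and Joly \cite{GJ}.
\end{enumerate}
The results are restricted to one space dimension and to a friction independent of $\eps$.

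\section{Model and main results}

\subsection{Underdamped Langevin field}

\subsubsection*{Potential function $U$}

\begin{assumption}[Asymmetric double well]\label{ass:U}
The function $U\in C^3(\R)$ has exactly three critical points $0<\sigma<s$, and
\[
U''(0)>0,\quad U''(s)>0,\quad U(s)<U(0)=0,\quad \liminf_{|u|\to\infty}\frac{uU'(u)}{u^2+|U(u)|}>0\;.
\]
\end{assumption}

Let $\omega=\sqrt{U''(0)}$ and $F(u)=\omega^2u-U'(u)$. Let $G$ be the retarded fundamental solution of $\mathcal P=\partial_t^2+\gamma\partial_t-\partial_x^2+\omega^2$, which is supported in $\{|x|\le t\}$. The solution $u=u^\eps$ of \eqref{eq:spde} with zero initial data, extended by zero to $t<0$, is defined by
\begin{equation}\label{eq:mild}
u=z+G*F(u),\qquad z=\sqrt{2\gamma\eps}\;G*(\xi\mathbf 1_{t>0})\;.
\end{equation}
If $F$ is Lipschitz, there is a unique continuous solution. In general, \eqref{eq:mild} defines $u$ at each point whose backward light cone contains no blow-up. The proof below shows that the points we consider have this property with probability tending to one.

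\subsubsection*{Critical droplet}

Let $b$ be the zero of $U$ in $(\sigma,s)$. The critical droplet is the even solution of $\varphi''=U'(\varphi)$ with $\varphi(0)=b$. Its energy $E$, and the constant $A$ for which $\varphi(x)\sim Ae^{-\omega|x|}$ at infinity, are
\[
E=\int_\R\varphi'^2=2\int_0^b\sqrt{2U(u)}\dd u,\qquad A=b\exp\int_0^b\Big(\frac{\omega}{\sqrt{2U(u)}}-\frac1u\Big)\dd u\;.
\]
The Hessian $\HH=-\partial_x^2+U''(\varphi)$ has the zero mode $\varphi'$, which changes sign once. Hence it has exactly one negative eigenvalue $-\lambda$. We set
\begin{equation}\label{eq:Gamma}
\mu=\frac{-\gamma+\sqrt{\gamma^2+4\lambda}}2,\qquad
\Gamma_\eps=\frac{\mu}{2\pi}\,\frac{A\,\omega^{3/2}}{\sqrt{\pi\eps}}\;e^{-E/\eps},\qquad \ell_\eps=\Gamma_\eps^{-1/2}\;.
\end{equation}

\subsubsection*{Travelling front}

There is a unique $c_{\rm p}>0$ for which $\Phi''+c_{\rm p}\Phi'=U'(\Phi)$ has a decreasing solution with $\Phi(-\infty)=s$ and $\Phi(+\infty)=0$. The equation \eqref{eq:spde} with $\eps=0$ then has the solution
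\begin{equation}\label{eq:front}
\Phi\bigg(\frac{x-c_*t}{\sqrt{1-c_*^2}}\bigg),\qquad c_*=\frac{c_{\rm p}}{\sqrt{\gamma^2+c_{\rm p}^2}}\;.
\end{equation}

\subsection{Notation}

\begin{notation}
Constants $C,c>0$ do not depend on $\eps$ and may change from line to line. All statements are meant for small $\eps$, and we write $\Gamma=\Gamma_\eps$ and $\ell=\ell_\eps$. The constants $\eta$ (small) and $R_0,R_*$ (large) are fixed in Sections \ref{sec:prelim} and \ref{sec:seed}.
\begin{itemize}
\item (Scales) $\Lambda=\lceil\log(1/\eps)\rceil$, $H=\Lambda^5$, $L=\Lambda^6$ and $n=\Lambda^7$.
\item (Boxes) The box $(i,j)$ is $[iH,(i+1)H]\times[jL,(j+1)L]$. It lies in \emph{row} $i$, its \emph{base} is $[jL,(j+1)L]$, and its \emph{parents} are the three boxes $(i-1,j')$ with $|j'-j|\le1$.
\item (Calm) A box is \emph{calm} if the set of times at which $|u|$ exceeds $\eta$ somewhere in the box has measure at most $\Lambda^3$.
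\item (Quiet) A point $(t,r)$ is \emph{quiet} if $|z|\le\eps^{0.2}$ on $[t-n,t+3n]\times[r-6n,r+6n]$.
\item (Seed) A function $v$ has a \emph{seed of size $R$} at $(t,x)$ if $|v-s|\le\eta$ on $[t-R_0,t]\times[x-R,x+R]$. The seed is \emph{strong} if $|v-s|\le\eta/2$ there. Unless otherwise stated, $R=R_*$.
\item (Controlled equation) The \emph{cost} of a control $h$ in
\begin{equation}\label{eq:control}
\partial_t^2v+\gamma\partial_tv=\partial_x^2v-U'(v)+h
\end{equation}
is $I(h)=\|h\|_{L^2}^2/(4\gamma)$. We let $\cS$ be the set of bounded continuous functions on $\R^2$ such that $v=G*(F(v)+h)$ with $I(h)\le E+1$. The subset for which $h=0$ is denoted by $\cS_0$.
\end{itemize}
\end{notation}

\subsection{Main result: nucleation and growth}

Let $\Pi$ be a Poisson point process of unit intensity on $\R_+\times\R$, and let
\begin{equation}\label{eq:K}
\mathcal K(\Pi)=\bigcup_{(t',x')\in\Pi}\{(t,x):|x-x'|\le c_*(t-t')\}\;.
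\end{equation}

\begin{thm}\label{thm:main}
Let $\gamma>0$ and let Assumption \ref{ass:U} hold. For all $y_1,\dots,y_m\in(0,\infty)\times\R$,
\[
\big(u^\eps(\ell_\eps y_i)\big)_{1\le i\le m}\underset{\eps\to0}{\longrightarrow}\big(s\,\mathbf 1_{\mathcal K(\Pi)}(y_i)\big)_{1\le i\le m}\qquad\text{in law.}
\]
\end{thm}

The point $(t,x)$ lies outside $\mathcal K(\Pi)$ exactly when $\Pi$ avoids a triangle of area $c_*t^2$. This gives the following consequence.

\begin{cor}[Avrami law]
For every $t>0$, we have $\PP\big(u^\eps(\ell_\eps t,0)>s/2\big)\to1-e^{-c_*t^2}$.
\end{cor}

Thus the lifetime of the metastable phase is of exact order $\eps^{1/4}e^{E/(2\eps)}$, and its law is not exponential.

\begin{rem}
Let $\HH_0=-\partial_x^2+\omega^2$. The computation in Section \ref{sec:gibbs} shows that
\[
\Gamma_\eps=\frac{\mu}{2\pi}\sqrt{\frac{E}{2\pi\eps}}\sqrt{\frac{\det\HH_0}{|\det'\HH|}}\;e^{-E/\eps},
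\]
where the prime omits the zero eigenvalue. This is Langer's formula. The factor $\mu/2\pi$ is the one found in \cite{LRS}, and $\sqrt{E/2\pi\eps}$ comes from translations.
\end{rem}

\begin{rem}
For the quartic potential given by $U'(u)=u(u-\sigma)(u-1)$, with $0<\sigma<1/2$, one has $\omega=\sqrt\sigma$, $c_{\rm p}=(1-2\sigma)/\sqrt2$ and $A=6\sqrt2\,\sigma/\sqrt{(2-\sigma)(1-2\sigma)}$.
\end{rem}

\subsection{Sketch of proof}\label{sec:sketch}

We begin with two reductions. Fix $\bar T$ such that all $y_i$ lie in $(0,\bar T)\times(-\bar T,\bar T)$, and let $P$ be the smallest multiple of $L$ exceeding $4\bar T\ell$. Since signals travel at speed one, we may take $\xi$ to be $P$-periodic in $x$. We put $\mathcal D=[0,3\bar T\ell]\times\R$.

Next, for large $N$, we modify $U$ outside $[-N,N]$ so that $U''$ moves continuously to the value $\omega^2$ over a very short interval and then stays there. This preserves Assumption \ref{ass:U}, $\Gamma$ and $c_*$. The truncated potentials satisfy
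\begin{equation}\label{eq:coer}
uU'(u)\ge c\,(u^2+|U(u)|)-C\qquad\text{with $c,C$ independent of $N$.}
\end{equation}
From now on $U$ is truncated, so that $F,F',F''$ are bounded. By the first two parts of the next proposition, if $N$ is a large constant, then $|u|<N$ on $\mathcal D$ with probability tending to one. So the truncation does not affect Theorem \ref{thm:main}.

\begin{prop}[Control of the noise]\label{prop:good}
There are events $\mathcal G_\eps$ with $\PP(\mathcal G_\eps)\to1$ such that the following hold.
\begin{enumerate}
\item Take $\eps_k\to0$, realizations in $\mathcal G_{\eps_k}$ and points $y_k\in\mathcal D$. Along a subsequence, $u^{\eps_k}(y_k+\cdot)$ converges locally uniformly to an element of $\cS$. The limit is in $\cS_0$ if $z(y_k+\cdot)\to0$ locally uniformly.
\item The elements of $\cS$ are bounded by a constant independent of $N$.
\item On $\mathcal G_\eps$, for every sequence $(r_k)_{0\le k\le2\bar T\ell/n}$ with $|r_{k+1}-r_k|\le2\Lambda^8$, all but a fraction $\eps^{0.4}$ of the points $(kn,r_k)$ are quiet.
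\end{enumerate}
\end{prop}

\begin{prop}[Spreading of the stable phase]\label{prop:seed}
There are $c_0\in(0,1)$ and $T_*>0$ with the following properties.
\begin{enumerate}
\item If $v\in\cS$ has a seed at $(t,x)$ and $|x'-x|\le c_0(t'-t-T_*)$, then $v$ has a seed in $[t'-T_*,t']\times\{x'\}$. On $\mathcal G_\eps$, the same is true of $u$ in $\mathcal D$.
\item Let $v\in\cS_0$. If $|v|\le\eta$, then $v\equiv0$. If $v$ has seeds at points $(t_k,0)$ with $t_k\to-\infty$, then $v\equiv s$.
\end{enumerate}
\end{prop}

\begin{prop}[Motion of a front]\label{prop:front}
Let $\delta>0$ be small and work on $\mathcal G_\eps$. Let $t_0\le2\bar T\ell$ be a multiple of $n$. Suppose that $(t_0,r)$ is quiet, and that the boxes of the row ending at $t_0$ with base in $(r,r+7n)$ are calm.
\begin{enumerate}
\item We have $|u|\le\eta$ on $[t_0,t_0+2n]\times[r+5n/2,r+7n/2]$.
\item Suppose also that there is a seed in $[t_0-T_*,t_0]\times[r-g,r]$, and let $g'=\max(g-c_0n/4,\delta n)$. Then there is $r'\in[r,r+3n]$ such that $|u|\le\eta$ on $[t_0,t_0+n]\times[r',r+4n]$ and there is a seed in $[t_0+n-T_*,t_0+n]\times[r'-g',r']$. If $g\le\delta n$, then moreover $|r'-r-c_*n|\le C\delta n$, with $C$ independent of $\delta$.
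\end{enumerate}
\end{prop}

\begin{prop}[Nucleation]\label{prop:nucl}
On an enlarged probability space, there is a $P$-periodic random set of \emph{marked} boxes in $[H,2\bar T\ell]\times\R$ with the following properties.
\begin{enumerate}
\item Within a period, boxes are marked independently, with a common probability $[1+o(1)]\,\Gamma HL$.
\item With probability tending to one, row $0$ is calm, and every box in $[H,2\bar T\ell]\times\R$ whose parents are calm is calm if it is unmarked and contains a seed if it is marked.
\end{enumerate}
\end{prop}

These propositions suffice for the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1.} Let $\Pi_\eps$ be the set of centers of marked boxes, divided by $\ell$. By Proposition \ref{prop:nucl}(1), its restriction to a period converges to a Poisson process of unit intensity. It is therefore enough to prove that $u(\ell y_i)-s\mathbf 1_{\mathcal K(\Pi_\eps)}(y_i)\to0$ in probability.

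Fix a small $\delta>0$. We work on $\mathcal G_\eps$ and on the event of Proposition \ref{prop:nucl}(2), and we also require the following:
\begin{itemize}
\item $|z|\le\eps^{0.2}$ within distance $\Lambda^8$ of each $\ell y_i$;
\item $\Pi_\eps$ has at most $\delta^{-1/4}$ points per period;
\item the boundary of each cone of $\mathcal K(\Pi_\eps)$ is at distance at least $\sqrt\delta$ from the $y_i$ and from the tips of the other cones.
\end{itemize}
The probability of all this tends to one as $\eps\to0$ and then $\delta\to0$. For the first item, see Lemma \ref{lem:gauss}.

\textbf{Step 2.} We construct increasing periodic sets $I_k\subset\R$, starting from $I_0=\emptyset$. Each is a union of closed intervals separated by gaps of length at least $\Lambda^9$. The endpoints are called \emph{fronts}, and each front carries a number $g$. We maintain two properties:
\begin{itemize}
\item[(a)] each box of the row ending at $kn$ whose base is disjoint from $I_k$ is calm;
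\item[(b)] for each right endpoint $r$ there is a seed in $[kn-T_*,kn]\times[r-g,r]$, and symmetrically for left endpoints.
\end{itemize}
To obtain $I_{k+1}$, consider a front $r$. If $(kn,r)$ is quiet, update $(r,g)$ by Proposition \ref{prop:front}(2) or its mirror image. Otherwise move $r$ outwards by $2\Lambda^8$ and add $2\Lambda^8$ to $g$. Next, for each marked box between times $kn$ and $(k+1)n$ whose base is disjoint from $I_k$, add the concentric interval of length $4\Lambda^8$, with $g=4\Lambda^8$ at both ends. Finally, fill the gaps shorter than $\Lambda^9$.

Suppose that the marked boxes of this step are at distance at least $\Lambda^9$ from each other and from the fronts. Boxes that are not calm can only spread from $I_k$ or from a marked box. They spread by at most $L$ per row, hence by at most $\Lambda^8$ during the step. At a quiet front they are stopped by the strip $[r',r+4n]$, in which $|u|\le\eta$. This proves (a). A marked box outside $I_k$ has calm parents and so contains a seed. With Propositions \ref{prop:seed}(1) and \ref{prop:front}(2), this proves (b).

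\textbf{Step 3.} Follow one front. By Proposition \ref{prop:good}(3), at most $C\eps^{0.4}\ell/n$ of its steps are not quiet. Hence $g=o(\ell)$ at all times. Each quiet step decreases $g$ by $c_0n/4$ until it reaches $\delta n$. So at most $C\Lambda(1+\eps^{0.4}\ell/n)$ steps are not quiet or start with $g>\delta n$, and their total duration and displacement are $o(\ell)$. Every other step moves the front by $c_*n+O(\delta n)$. Consequently, over any part of its life of duration $t$, a front moves by $c_*t+O(\delta\ell)$.

In particular each front stays within $O(\delta\ell)$ of the boundary of a cone of $\ell\,\mathcal K(\Pi_\eps)$. By Step 1, this justifies inductively the separation assumed in Step 2.

\textbf{Step 4.} Let $y_i=(t,x)$, and suppose first that $y_i\notin\mathcal K(\Pi_\eps)$. Choose $k$ with $\ell t\in[kn+n/2,kn+3n/2]$. Points enter the sets $I_j$ only within distance $2\Lambda^9$ of a front or of a marked box. By Step 3, $\ell x$ is thus at distance of order $\ell$ from $I_k$. Proposition \ref{prop:front}(1) with $r=\ell x-3n$ gives $|u|\le\eta$ within distance $n/2$ of $\ell y_i$. By Propositions \ref{prop:good}(1) and \ref{prop:seed}(2), $u(\ell y_i)\to0$ uniformly on our event.

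Suppose now that $y_i$ lies in the cone with tip $(t',x')\in\Pi_\eps$. The point $\ell x'$ belongs to $I_k$ from time $\ell t'+n$ on. The endpoints of its component move as fronts and jump outwards at mergers. So they lag behind the cone by at most $O(\delta^{3/4}\ell)$, and $\ell x$ enters $I_k$ at a time $kn\le(t-\sqrt\delta/2)\ell$. Since $g=o(\ell)$, there is a seed within distance $o(\ell)$ of $(kn,\ell x)$. By Proposition \ref{prop:seed}(1), there is a seed at position $\ell x$ in every time interval of length $T_*$ between $(t-\sqrt\delta/4)\ell$ and $2\bar T\ell$. Propositions \ref{prop:good}(1) and \ref{prop:seed}(2) now give $u(\ell y_i)\to s$.
\end{proof}

\noindent\textbf{Outline of the article.}
\begin{itemize}
\item Section \ref{sec:prelim} collects basic estimates and proves Proposition \ref{prop:good}.
\item Sections \ref{sec:seed} and \ref{sec:front} treat growth, that is, Propositions \ref{prop:seed} and \ref{prop:front}.
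\item Section \ref{sec:nucl} reduces Proposition \ref{prop:nucl} to Langer's formula on a ring.
\item Sections \ref{sec:ring} and \ref{sec:lemmas} prove that formula.
\end{itemize}

\section{Preliminary analysis}\label{sec:prelim}

\subsection{The linear equation}

In terms of the Bessel function $J_0$,
\[
G(t,x)=\tfrac12e^{-\gamma t/2}J_0\Big(\sqrt{(\omega^2-\gamma^2/4)(t^2-x^2)}\Big)\mathbf 1_{|x|<t}\;.
\]
Thus the space-time gradient $\nabla G$ is a measure, and there are $C_G,\beta>0$ such that
\begin{equation}\label{eq:G}
\|G(t,\cdot)\|_{L^\infty}+\|G(t,\cdot)\|_{L^1}+|\nabla G(t,\cdot)|(\R)\le C_Ge^{-\beta t}\;.
\end{equation}
Moreover $\|G(\cdot+y)-G\|_{L^2}^2\le C|y|$. Convolution with $G$ therefore maps $L^\infty(\R^2)$ to Lipschitz functions, and $L^2(\R^2)$ to bounded $C^{1/2}$ functions with gradient in $L^\infty_tL^2_x$. In particular, the elements of $\cS$ are bounded in $C^{1/2}$ and have bounded energy on unit intervals, and those of $\cS_0$ are uniformly Lipschitz. The same mapping properties hold uniformly on long rings.

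\begin{lem}\label{lem:gauss}
Let $Z$ be a continuous centered Gaussian field on a rectangle with sides at most $\Lambda^9$, such that $\EE Z(y)^2\le C\eps$ and $\EE|Z(y)-Z(y')|^2\le C\eps|y-y'|$. Then $\EE\|Z\|_\infty^2\le C\eps\Lambda$, and
\[
\PP(\|Z\|_\infty>x)\le e^{-cx^2/\eps}\qquad\text{for }x\ge\eps^{0.49}.
\]
Moreover, for each $I>0$, with probability at least $1-e^{-I/\eps}$ the field $Z$ is uniformly within $\eps^{0.48}$ of a function whose squared Cameron-Martin norm is at most $2I/\eps$.
\end{lem}

\begin{proof}
The first two claims follow from Dudley's bound and Gaussian concentration. Borell's inequality \cite{Borell} states that a set of Gaussian measure at least $1/2$, enlarged by the Cameron-Martin ball of radius $r$, has measure at least $1-e^{-r^2/2}$. Apply it to $\{\|Z\|_\infty\le\eps^{0.48}\}$.
\end{proof}

For $Z=z$, the approximating functions are the $G*h$ with $I(h)\le I$.

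We shall use Gr\"onwall's lemma in the following form. Let $0\le k\le C$, with $k\le\beta/2$ outside a set of measure $m$. Then
\begin{equation}\label{eq:gronwall}
S(t)\le a+Ce^{-\beta t}+\int_0^te^{-\beta(t-t')}k(t')S(t')\dd t'\ \Longrightarrow\ S(t)\le Ce^{Cm}\big(a+e^{-\beta t/2}\big).
\end{equation}

\subsection{Stability of the two phases}

Define $G_s$ and $F_s(v)=U''(s)(v-s)-U'(v)$ as $G$ and $F$, with the minimum $s$ in place of $0$. Then $v-s=G_s*F_s(v)$ for $v\in\cS_0$, and we may assume that $G_s$ also satisfies \eqref{eq:G}. We take $\eta$ so small that
\[
2\eta<b,\qquad b+\eta<s-\eta,\qquad U(v)-U(s)\ge|U(s)|/2\ \text{ for }v\le b+\eta,
\]
and that $C_G|F'|\le\beta/2$ on $[-2\eta,2\eta]$ and $C_G|F_s'|\le\beta/2$ on $[s-2\eta,s+2\eta]$. The next lemma and \eqref{eq:seedenergy} below hold if $\eta$ is small enough and then $R_0$ is large enough. This fixes $\eta$ and $R_0$.

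\begin{lem}\label{lem:stable}
Let $\Sigma=[-R_0,0]\times[x_1,x_2]$ and $\Delta=\{t\ge0,\ x_1+R_0+t\le x\le x_2-R_0-t\}$. The following statements and their translates hold.
\begin{enumerate}
\item Let $u=z+G*F(u)$. If $|z(t,x)|\le\eta/4$ and $|u|\le2\eta$ on $\{(t',x'):|x'-x|\le t-t'\le R_0\}$, then $|u(t,x)|\le\eta/2$.
\item If such a $u$ satisfies $|u|\le2\eta$ on $\Sigma$, then $|u|\le\eta/2$ on $\Delta$ for as long as $|z|\le\eta/4$ there.
\item If $v\in\cS_0$, $a\in\{0,s\}$ and $|v-a|\le\eta$ on $\Sigma$, then $|v-a|+|\nabla v|\le Ce^{-ct}$ on $\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) we have $|u(t,x)|\le\eta/4+C\eta^2+Ce^{-\beta R_0}$. Part (2) follows by continuity, because the triangle attached to a point of $\Delta$ lies in $\Delta\cup\Sigma$. The same argument applies at $s$, so in (3) we have $|v-a|\le\eta$ on $\Delta$. Now apply \eqref{eq:gronwall} to the supremum of $|v-a|$ over the sections of $\Delta$, and use
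\begin{equation}\label{eq:grad}
\nabla v=\nabla G*(F(v)-F(a))\;.\qedhere
\end{equation}
\end{proof}

\subsection{Energy dissipation}

Let $\mathfrak e=\frac12v_t^2+\frac12v_x^2+U(v)$ and $\mathfrak e_s=\mathfrak e-U(s)\ge0$. A solution of \eqref{eq:control} satisfies $\partial_t\mathfrak e=\partial_x(v_tv_x)-\gamma v_t^2+hv_t$. For a Lipschitz weight $0\le\chi(x)\le1$ with compact support or exponential decay, it follows that
\begin{equation}\label{eq:energy}
\frac{\mathrm d}{\mathrm dt}\int\chi^2\mathfrak e+\frac\gamma2\int\chi^2v_t^2\le C\int\chi'^2v_x^2+C\int h^2,
\end{equation}
and likewise for $\mathfrak e_s$.

An \emph{equilibrium} is a bounded solution of $q''=U'(q)$ on $\R$. Since $q'^2/2-U(q)$ is constant, an equilibrium either equals $s$ or takes its values in $[0,b]$. The only ones in $H^1(\R)$ are $0$ and the translates of $\varphi$.

\begin{lem}\label{lem:active}
Given $M$ and $\vartheta>0$, and $R_1>0$, there are $R_2,d_0>0$ with the following property. Let $v$ solve \eqref{eq:control} on $[-R_2,R_2]^2$, with $C^{1/2}$ norm at most $M$ and $\iint(v_t^2+h^2)\le d_0$ on this square. Then $v$ is within $\vartheta$ of an equilibrium on $[-R_1,R_1]^2$.
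\end{lem}

\begin{proof}
A sequence of counterexamples with $R_2\to\infty$ and $d_0\to0$ has a subsequence converging locally uniformly to an equilibrium.
\end{proof}

Given $\vartheta$ and $R_1$, we call a point \emph{active} if $\iint(v_t^2+h^2)>d_0$ on the square of side $2R_2$ centered at it. The number of active points of a unit lattice in a region is at most a constant times $\iint(v_t^2+h^2)$ over a bounded enlargement of that region.

\subsection{Proof of Proposition \ref{prop:good}}

(1) We require on $\mathcal G_\eps$ that, on the square of side $\Lambda$ centered at any integer point of one period of $\mathcal D$, $z$ be within $\eps^{0.48}$ of some $G*h$, where $h$ has cost at most $E+1$ per period. There are $O(\ell^2)=O(e^{E/\eps})$ such squares, so this has probability tending to one by Lemma \ref{lem:gauss}. After translation by $y_k$, the controls converge weakly in $L^2_{\rm loc}$ along a subsequence, to a limit $h$ with $I(h)\le E+1$. Then $z(y_k+\cdot)\to G*h$ locally uniformly. The functions $G*F(u)$ are uniformly bounded and Lipschitz, and we can pass to the limit in \eqref{eq:mild}.

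(2) Let $\chi=e^{-\kappa|x-x_0|}$ and $Y(t)=\int\chi^2(\mathfrak e_s+\kappa vv_t+\kappa\gamma v^2/2)$. We have
\[
\frac{\mathrm d}{\mathrm dt}\int\chi^2\Big(vv_t+\frac\gamma2v^2\Big)=\int\chi^2\big(v_t^2-v_x^2-vU'(v)+hv\big)-2\int\chi\chi'vv_x\;.
\]
Together with \eqref{eq:energy} and \eqref{eq:coer}, this gives, for small $\kappa$,
\[
Y'\le-cY+C+C\|h(t)\|_{L^2}^2,\qquad Y\ge c\int\chi^2(v^2+v_x^2),
\]
with constants independent of $N$. Since $Y$ is bounded on $\R$, we get $Y\le C$, and hence $|v(t,x_0)|\le C$.

(3) Let $K\asymp\ell/n$ be the number of indices $k$. For an integer sequence $(j_k)$ with $0\le j_0\le P$ and $|j_{k+1}-j_k|\le2$, set
\[
\Psi^2=\sum_k\sup\big\{z(t,x)^2:\ |t-kn|\le3n,\ |x-j_k\Lambda^8|\le2\Lambda^8\big\}\;.
\]
Lemma \ref{lem:gauss} gives $\EE\Psi^2\le CK\eps\Lambda$. By \eqref{eq:G} we have $\|G*h(t)\|_\infty^2\le C\int_{-\infty}^te^{-c(t-t')}\|h(t')\|_{L^2}^2\dd t'$. Hence $\Psi$ is $C\sqrt\eps$-Lipschitz under $L^2$ shifts of $\xi$, and Gaussian concentration yields
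\[
\PP(\Psi^2>K\eps^{0.8})\le\exp(-cK\eps^{-0.2})\;.
\]
There are at most $(P+1)5^K$ sequences, so we may require on $\mathcal G_\eps$ that $\Psi^2\le K\eps^{0.8}$ for all of them. Given $(r_k)$, assume by periodicity that $0\le r_0\le P$, and take $j_k=\lfloor r_k/\Lambda^8\rfloor$. Each point that is not quiet contributes at least $\eps^{0.4}$ to $\Psi^2$. \qed

\section{Proof of Proposition \ref{prop:seed}}\label{sec:seed}

The proof is based on the following lemma, which also defines $R_*$.

\begin{lem}\label{lem:triple}
There are $K>1$ and $R_*$ such that, if $R\ge R_*$ and $v\in\cS$ has a seed of size $R$ at $(0,0)$, then $v$ has a strong seed of size $3R$ at $(t,0)$ for some $t\in[KR,2KR]$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:seed}]
(1) Put $T_*=2KR_*$ and $c_0=1/K$. By the lemma, a seed of $v$ at $(t,x)$ is followed, after a time between $T_*/2$ and $T_*$, by seeds at all positions within $2R_*$ of $x$. The same holds for $u$. Indeed, by Proposition \ref{prop:good}(1), a sequence of counterexamples would have a limit in $\cS$ with a seed, and the strong seed provided by the lemma would be a seed of the approximating functions. Now iterate, moving towards $x'$ by $2R_*=c_0T_*$ at each step and staying at $x'$ once it is reached.

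(2) The first claim follows from Lemma \ref{lem:stable}(3). For the second, fix $t$. Iterate Lemma \ref{lem:triple} from $(t_k,0)$, and stop at the last seed whose time $t'$ and size $R$ satisfy $t'\le t-R$. Then $t-t'\le(2K+3)R$, and $R\to\infty$ as $k\to\infty$. By Lemma \ref{lem:stable}(3), $\mathfrak e_s\le Ce^{-cR}$ on $[-R/4,R/4]$ at time $t'+R/2$. With $\chi=e^{-\kappa|x|}$, the right side of \eqref{eq:energy} is at most $C\kappa^2\int\chi^2\mathfrak e_s$. Therefore
\[
\int\chi^2\mathfrak e_s(t)\le C\kappa^{-1}e^{C\kappa^2(2K+3)R}\big(e^{-cR}+e^{-\kappa R/2}\big)\;.
\]
For small $\kappa$ this tends to zero as $R\to\infty$, so $v(t,\cdot)\equiv s$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:triple}]
We have $\nabla v=\nabla G*(F(v)-F(s))+\nabla G*h$. At time $0$, the first term is at most $C(\eta+e^{-\beta R_0})$ for $|x|\le R-R_0$, and the second is bounded in $L^2(\R)$. Our choice of $\eta$ and $R_0$ thus gives, for large $R$,
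\begin{equation}\label{eq:seedenergy}
\int_{-R}^R\mathfrak e_s(0,x)\dd x\le|U(s)|R/4\;.
\end{equation}
We apply \eqref{eq:energy} with two weights of slope $O(1/R)$, for which $\int\chi'^2v_x^2\le C/R$. A weight supported in $[-R,R]$ gives
\begin{equation}\label{eq:low}
\int_{-R/2}^{R/2}\mathfrak e_s(t,x)\dd x\le|U(s)|R/4+CK\qquad\text{for }0\le t\le3KR\;.
\end{equation}
A weight supported in $[-5R,5R]$ gives $\int_0^{3KR}\int_{-4R}^{4R}v_t^2\le C(R+K)$.

Define active points with $\vartheta=\eta/2$ and $R_1=R_0+2$. For large $R$, at most $C_1(R+K)$ integer points of $[KR,2KR]\times[-3R,3R]$ are active, where $C_1$ is independent of $K$ and $R$. Fix $K=2C_1+2$. If $R$ is large, there is an integer time $t\in[KR,2KR]$ at which none of these points is active. Around each of them, either $|v-s|\le\eta/2$ or $v\le b+\eta/2$. Neighboring squares overlap, so the same alternative holds at all of them. The second alternative would give $\mathfrak e_s(t,\cdot)\ge|U(s)|/2$ on $[-R/2,R/2]$, which contradicts \eqref{eq:low} for large $R$.
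\end{proof}

\section{Proof of Proposition \ref{prop:front}}\label{sec:front}

We need two deterministic lemmas. The first says that, without seeds, the metastable phase is invaded only slowly. The second identifies the speed when seeds stay close to its edge.

\begin{lem}\label{lem:noseed}
There is $T_1\ge R_0$ with the following property. If $v\in\cS_0$ has no strong seed and $|v|\le\eta$ on $[-R_0,0]\times[0,\infty)$, then $|v|\le\eta/2$ on $[T_1-R_0,T_1]\times[c_0T_1/2,\infty)$.
\end{lem}

\begin{lem}\label{lem:speed}
Let $v\in\cS_0$, let $D'>0$, and let $r:\R\to\R$ be Lipschitz with $c_0/2\le\dot r\le2$. Suppose that $|v(t,x)|\le\eta$ for $x\ge r(t)+D'$, and that there is a seed within distance $D'$ of every point $(t,r(t))$. Then $r(t)/t\to c_*$ as $t\to+\infty$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:front}]
\textbf{Step 1.} The times in $[t_0-H,t_0]$ at which $|u|>\eta$ somewhere in $[r+L,r+6n]$ have measure at most $7\Lambda^4=o(H)$. So they have measure $o(1)$ in some interval of length $R_0$ contained in $[t_0-H,t_0-R_0]$. As $u-z$ is uniformly Lipschitz and $(t_0,r)$ is quiet, $|u|\le2\eta$ on $[r+L,r+6n]$ throughout that interval. By Lemma \ref{lem:stable}(2), $|u|\le\eta/2$ on the trapezoid above it, up to time $t_0+3n$. This proves (1). The trapezoid also contains
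\begin{equation}\label{eq:two}
[t_0-R_0,t_0]\times[r+2L,r+4n]\quad\text{and}\quad[t_0,t_0+n+2H]\times[r+3n,r+4n]\;.
\end{equation}

\textbf{Step 2.} Let $D$ be a large constant and $t_k=t_0+kT_1$. We define a piecewise linear function $r(t)$ on $[t_0,t_0+n+H]$, with $r(t_0)=r+2L$. Call $t_k$ a \emph{contact} if there is a seed within distance $D$ of $(t_k,r(t_k))$. The slope on $[t_k,t_{k+1}]$ is $2$ if $t_k$ is a contact, and $c_0/2$ otherwise.

We claim that $|u|\le\eta$ on $[t_k-R_0,t_k]\times[r(t_k),r+4n]$. This holds for $k=0$ by \eqref{eq:two}. If it holds for $k$, then Lemma \ref{lem:stable}(2) and \eqref{eq:two} give $|u|\le\eta$ on $[t_k,t_{k+1}]\times[r(t_k)+2T_1,r+4n]$. This settles the case of a contact. In the other case we also need $|u|\le\eta$ on
\[
[t_{k+1}-R_0,t_{k+1}]\times[r(t_k)+c_0T_1/2,\ r(t_k)+2T_1]\;.
\]
If this failed along a sequence with $D\to\infty$ and $\eps\to0$, Proposition \ref{prop:good}(1) would produce a counterexample to Lemma \ref{lem:noseed}. So we can fix $D$ such that the claim holds. We have also shown that
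\begin{equation}\label{eq:ahead}
|u(t,x)|\le\eta\quad\text{for }t_0\le t\le t_0+n+H,\quad r(t)+2T_1\le x\le r+4n\;.
\end{equation}
Put $r'=r(t_0+n)+2T_1$, which lies in $[r,r+3n]$.

\textbf{Step 3.} By Proposition \ref{prop:seed}(1), seeds spread at speed $c_0$, and by \eqref{eq:ahead} they cannot overtake $r(t)+2T_1$. In the absence of contacts, $r(t)$ has speed $c_0/2$. Hence, if there is a seed within distance $a$ of $(t_k,r(t_k))$, a contact occurs in $(t_k,t_k+C(a+1)]$, provided that this interval ends before $t_0+n+H$. In particular, after the first contact, contacts recur at bounded intervals.

Suppose that there is no contact in $[t_0,t_0+n-H]$. Then $r'\le r+c_0n/2+3L$, while the given seed spreads over a distance $c_0(n-T_*)$. This yields the required seed. Otherwise, there is a contact $t_k$ in $[t_0+n-H,t_0+n-H/2]$. It yields a seed in $[t_0+n-T_*,t_0+n]\times\{r(t_k)\}$, and $0\le r'-r(t_k)\le3H\le\delta n$.

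\textbf{Step 4.} Let $g\le\delta n$. By Step 3, the first contact occurs at a time $t'\le t_0+C\delta n$. There is an integer $j_\delta$ such that, for every $t\in[t'+\Lambda,t_0+n]$,
\[
|r(t+j)-r(t)-c_*j|\le\delta j\qquad\text{for some }j\in\{1,\dots,j_\delta\}\;.
\]
Indeed, take counterexamples with $j_\delta\to\infty$ and $\eps\to0$, and center them at $(t,r(t))$. By Proposition \ref{prop:good}(1), \eqref{eq:ahead} and Step 3, a subsequence converges to a pair as in Lemma \ref{lem:speed}, with $|r(j)-c_*j|\ge\delta j$ for all $j\ge1$. This is impossible. Concatenating these time intervals gives $|r'-r-c_*n|\le C\delta n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:noseed}]
We first show that, uniformly in $v$,
\begin{equation}\label{eq:sublinear}
\int_{\sqrt T}^T\int_0^{3T}v_t^2=o(T)\qquad\text{as }T\to\infty\;.
\end{equation}
Let $\chi$ equal $1$ on $[0,3T]$ and decrease linearly to $0$ over a distance $\sqrt T$. The right side of \eqref{eq:energy} is then $O(T^{-1/2})$. By Lemma \ref{lem:stable}(3), $\int\chi^2\mathfrak e\le C\sqrt T$ at time $\sqrt T$. Thus
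\begin{equation}\label{eq:diss}
\frac\gamma2\int_{\sqrt T}^t\int\chi^2v_t^2\le C\sqrt T-\int\chi^2\mathfrak e(t)\qquad\text{for }\sqrt T\le t\le3T\;.
\end{equation}
The right side is at most $CT$. Define active points with $\vartheta\le\eta/2$ and $R_1=R_0+R_*$. There is then an integer time $t\in[T,2T]$ at which at most $C_\vartheta$ integer points of $[0,3T]$ are active. Near the others $v\le b+\vartheta$, because there is no strong seed, and so $\mathfrak e\ge-C\vartheta$. For this $t$, the right side of \eqref{eq:diss} is at most $C\vartheta T+C\sqrt T+C_\vartheta$. Since $\vartheta$ is arbitrary, \eqref{eq:sublinear} follows.

Now let $T_2=4R_0/c_0$, take $T$ to be a multiple of $T_2$, and divide $[0,T]$ into intervals of length $T_2$. Suppose that $|v|\le\eta$ on $[t-R_0,t]\times[r,\infty)$. By Lemma \ref{lem:stable}(2), $|v|\le\eta/2$ on $[t,t+T_2]\times[r+2T_2,\infty)$. If also $|v|\le2\eta$ on $[t,t+T_2]\times[r,r+2T_2]$, then Lemma \ref{lem:stable}(1) gives $|v|\le\eta/2$ on $[t,t+T_2]\times[r+R_0,\infty)$. If not, then $\iint v_t^2\ge c$ on that rectangle, since $v$ is uniformly Lipschitz. By \eqref{eq:sublinear}, this happens for only $o(T)$ of the intervals. Starting from $r=0$, we thus end with $r\le c_0T/4+o(T)$. It remains to take $T_1=T$ large.
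\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:speed}]
We use the following case of \cite[Theorem 1.1]{GJ}, rescaled to our units. \emph{Let $v$ solve \eqref{eq:control} with $h=0$ and any $\gamma>0$. Suppose that, at time $0$, $(v,v_x,v_t)$ is bounded, uniformly continuous, and tends to $(s,0,0)$ at $-\infty$ and to $(0,0,0)$ at $+\infty$. Then the difference between $v$ and some translate of \eqref{eq:front} tends to zero as $t\to+\infty$, uniformly in $x$.}

If $x_k\to+\infty$, every limit of $v(\cdot,x_k+\cdot)$ is bounded by $\eta$. If $x_k\to-\infty$, then $x_k=r(t_k)$ with $t_k\to-\infty$. By Proposition \ref{prop:seed}(1), every limit of $v(\cdot,x_k+\cdot)$ then has seeds on $\{x=0\}$ at arbitrarily negative times. By Proposition \ref{prop:seed}(2), the limits are $0$ in the first case and $s$ in the second. The hypotheses on $\nabla v$ follow from \eqref{eq:grad}. Hence $v$ converges to a travelling front. Since $|v|\le\eta$ at $(t,r(t)+D')$, while $|v-s|\le\eta$ at a point at bounded distance from it, $r(t)-c_*t$ stays bounded as $t\to+\infty$.
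\end{proof}

\section{Proof of Proposition \ref{prop:nucl}}\label{sec:nucl}

\subsection{The field on a ring}

Let $L'\in[L,2L]$, $H'\in[H,2H]$ and $\T=\R/L'\mathbb Z$. We denote by $w$ a solution of \eqref{eq:spde} on $\T$. The pair $(w,\partial_tw)$ is a Markov process in $C(\T)\times H^{-1}(\T)$. Let $\mathfrak m_0$ be the centered Gaussian measure under which $u$ and $p$ are independent, with covariances $\eps\HH_0^{-1}$ and $\eps\,\mathrm{Id}$. Define the finite, unnormalized, Gibbs measure
\[
\mathfrak m(\mathrm du,\mathrm dp)=\exp\Big(-\frac1\eps\int_\T\big(U(u)-\tfrac12\omega^2u^2\big)\Big)\mathfrak m_0(\mathrm du,\mathrm dp)\;.
\]
It is invariant, and the associated stationary measure $\QQ$ on two-sided paths is invariant under $w(t)\mapsto w(-t)$. These standard facts hold for the Galerkin approximations, which are finite-dimensional underdamped Langevin processes, and they pass to the limit because $F$ is bounded and Lipschitz. So under $\QQ$, given the state $(u,p)$ at time $0$, the paths $(w(\pm t))_{t\ge0}$ solve \eqref{eq:spde} with data $(u,\pm p)$ and independent noises.

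Let $\cB=\{\|u\|_\infty\le\eps^{0.4}\}$ and $\nu=\mathfrak m(\,\cdot\,|\,\cB)$. On $\cB$ the density of $\mathfrak m$ is $1+O(L\eps^{0.2})$. Hence
\begin{equation}\label{eq:nu}
\mathfrak m(\cB)=1+o(1),\qquad\nu\le2\mathfrak m,\qquad\nu\le2\mathfrak m_0\;.
\end{equation}

Given a constant $M$, say that $w$ is \emph{tame} up to time $\tau$ if $|w|\le M$ on $[0,\tau]\times\T$ and the set $\{t\in[0,\tau]:\|w(t)\|_\infty>\eta/2\}$ has measure at most $\Lambda^3$. We consider two disjoint events.
\begin{itemize}
\item $w$ \emph{persists} if it is tame up to time $H'$ and $w\le b+\eta$ on $[0,H']\times\T$.
\item $w$ \emph{nucleates} if it has a strong seed at some $(\tau,x)\in[2\Lambda^4,H']\times[2H',L'-2H']$ and is tame up to time $\tau$.
\end{itemize}

\begin{thm}[Langer's formula]\label{thm:ring}
For a suitable constant $M$,
\[
\PP_\nu(w\text{ nucleates})=[1+o(1)]\,\Gamma H'L',\qquad\PP_\nu(w\text{ does not persist})=[1+o(1)]\,\Gamma H'L'\;.
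\]
Starting from zero data, $w$ persists with probability at least $1-e^{-3E/(4\eps)}$.
\end{thm}

The proof is given in Section \ref{sec:ring}.

\subsection{Coupling}

\begin{lem}\label{lem:couple}
Let $u$ and $w$ be continuous solutions of \eqref{eq:spde} with the same noise in $\Delta=\{0\le t\le\tau,\ t\le x\le L'-t\}$, both bounded by a constant. Suppose that the times in $[0,\tau]$ at which $|w|>\eta$ somewhere in $\Delta$, and the times in $[0,\Lambda^4]$ at which $|u|>\eta$ somewhere in $\Delta$, have total measure at most $4\Lambda^3$. Then $|u-w|\le\eta/2$ on $\Delta\cap\{t\ge\Lambda^4\}$.
\end{lem}

\begin{proof}
Let $f=u-w$, and let $\chi(t)$ be smooth, equal to $0$ for $t\le1/2$ and to $1$ for $t\ge1$. In $\Delta$ we have
\[
\mathcal P(\chi f)=\chi\,(F(u)-F(w))+2\partial_t(\chi'f)+(\gamma\chi'-\chi'')f\;.
\]
Convolve with $G$ and use \eqref{eq:G}. The supremum $S(t)$ of $|f|$ over the section of $\Delta$ satisfies the hypothesis of \eqref{eq:gronwall} with $a=0$, where $k(t)\le\beta/2$ whenever $|u|,|w|\le2\eta$ on the section. Thus $S(t)\le C\exp(C\Lambda^3-\beta t/2)$ for $t\le\Lambda^4$, and afterwards for as long as $S\le\eta$. This bound is $o(1)$ for $t\ge\Lambda^4$, so it holds up to time $\tau$.
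\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nucl}]
To each box $(i,j)$ of a period, with $i\ge1$, we attach two ring processes. Both start at time $iH-\Lambda^4$ from independent data of law $\nu$, and both are driven by the restriction of $\xi$. The \emph{inner} one lives on $[jL,(j+1)L]$ for a time $H$. The \emph{outer} one lives on $[jL-2H,(j+1)L+2H]$ for a time $H+\Lambda^4$. We mark the box if the inner process nucleates. The inner processes use disjoint parts of $\xi$, so (1) follows from Theorem \ref{thm:ring}.

If the inner process nucleates, the outer one does not persist, since otherwise Lemma \ref{lem:couple} would give it a seed. By Theorem \ref{thm:ring}, the probabilities of these two nested events differ by $o(\Gamma HL)$. There are $O(1/(\Gamma HL))$ boxes. So, with probability tending to one, the outer process of every unmarked box persists.

On $\mathcal G_\eps$ the field $u$ is bounded. If the parents of a box are calm, apply Lemma \ref{lem:couple} to $u$ and the outer process when the box is unmarked, and to $u$ and the inner process when it is marked. The box is calm in the first case and contains a seed in the second. Finally, on each of the $O(\ell)=O(e^{E/(2\eps)})$ boxes of row $0$, the field coincides with a ring process with zero data. So all of them are calm with probability tending to one.
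\end{proof}

\section{Proof of Theorem \ref{thm:ring}}\label{sec:ring}

From now on we write $L,H$ for $L',H'$. We let $V(u,p)=\int(\frac12p^2+\frac12u_x^2+U(u))$ and $V(u)=V(u,0)$, and $\langle\cdot,\cdot\rangle$ is the product of $L^2(\T)$. Three small constants appear: first $\rho<\eta$, then $\alpha_0$ depending on $\rho$, and then $\delta$ depending on both. This $\delta$ is unrelated to that of Section \ref{sec:sketch}.

\subsection{Coordinates near the critical droplet}

We regard $\varphi$ as an even function on $\T$ by cutting it off smoothly between $|x|=L/4$ and $|x|=L/3$. This causes errors $O(e^{-cL})$, which are smaller than every power of $\eps$. By the exponential localization of eigenfunctions below $\omega^2$, the operator $\HH$ on $\T$ has two eigenvalues $-\lambda+O(e^{-cL})$ and $\lambda_0=O(e^{-cL})$, and the others are at least $c$. The first two normalized eigenfunctions are $\psi$, which is even and positive, and $\psi_0$, which is odd. Up to exponentially small errors, they are the ground state on the line and $\varphi'/\sqrt E$. We keep the letters $\lambda,\mu$ for the values on the ring.

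Let $d(u)=\inf_a\|u(\cdot+a)-\varphi\|_\infty$. When $u(\cdot+a)$ is close to $\varphi$, the derivative of $a\mapsto\langle u(\cdot+a),\psi_0\rangle$ is close to $\sqrt E$. So there is $\rho_0>0$ such that every $u$ with $d(u)\le\rho_0$ has a unique representation
\[
u(\cdot+a)=\varphi+\theta\psi+\zeta,\qquad\zeta\perp\psi,\psi_0,\qquad c\,d(u)\le|\theta|+\|\zeta\|_\infty\le C\,d(u)\;.
\]
We call $a$ the \emph{center} of $u$. The function $\theta=\theta(u)$ is Lipschitz for the uniform norm. We take $\rho\ll\rho_0$ and put $\cN=\{d\le\rho\}$. On $\{\psi,\psi_0\}^\perp$ we have $\HH\ge c\,\HH_0$ as forms. By Taylor's formula, for $|\theta|+\|\zeta\|_\infty\le C\rho$ the energy is therefore convex in $\zeta$, and
\begin{equation}\label{eq:taylor}
\begin{aligned}
V(\varphi+\theta\psi+\zeta)&\ge E-C\theta^2+c\|\zeta\|_{H^1}^2-o(1),\\
V(\varphi+\theta\psi)&\le E+o(1)\;.
\end{aligned}
\end{equation}

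\subsection{The Gibbs measure near the critical droplet}\label{sec:gibbs}

Let $\zeta$ be the centered Gaussian field on $\{\psi,\psi_0\}^\perp$ with covariance $\eps\HH^{-1}$, and let $p$ be an independent white noise of variance $\eps$. The covariance of $\zeta$ is at most $C\eps\HH_0^{-1}$. So Lemma \ref{lem:gauss} applies to $\zeta$, and to the solution of the linear equation with data $(\zeta,p)$. Put $\kappa_\eps=\Gamma\sqrt{2\pi\lambda/\eps}\,/\mu$.

\begin{lem}\label{lem:laplace}
For every translation-invariant $f\ge0$ that vanishes for $u\notin\cN$,
\[
\int f\dd\mathfrak m=L\kappa_\eps\int_\R e^{\lambda\theta^2/(2\eps)}\,\EE\big[f(\varphi+\theta\psi+\zeta,p)\,J(\theta,\zeta)\big]\dd\theta\;.
\]
Here $J=1+o(1)$ uniformly for $|\theta|+\|\zeta\|_\infty\le C\eps^{0.4}$, and $J\le C\exp\big(C\rho(\theta^2+\|\zeta\|_{L^2}^2)/\eps\big)$ on $\cN$.
\end{lem}

\begin{proof}
We use the center as a coordinate. By translation invariance, it contributes the factor $L$, the constraint $\delta_0(\langle u,\psi_0\rangle)$, and the Jacobian $|\langle u,\psi_0'\rangle|=\sqrt E+O(d(u))+o(1)$. Let $\widetilde\HH$ be $\HH$ with its two lowest eigenvalues replaced by $1$. Shift $u$ by $\varphi$ using the Cameron-Martin formula, and change the covariance from $\eps\HH_0^{-1}$ to $\eps\widetilde\HH^{-1}$. This gives the stated identity with
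\[
\kappa_\eps J=\frac{|\langle u,\psi_0'\rangle|}{2\pi\eps}\,\det(\widetilde\HH\,\HH_0^{-1})^{-1/2}\,e^{-(E+\mathcal R)/\eps},
\]
where the Taylor remainder satisfies $|\mathcal R|\le C\|u-\varphi\|_\infty\|u-\varphi\|_{L^2}^2+Ce^{-cL}$.

It remains to find the determinant. For $\varsigma$ near $0$, let $D_L(\varsigma)=\det\big((\HH-\varsigma)(\HH_0-\varsigma)^{-1}\big)$. On the support of $\varphi$, the free resolvents of the ring and of the line differ by an exponentially small operator of rank two. So $D_L$ converges locally uniformly to the corresponding determinant $D$ on the line. Now $\det(\widetilde\HH\,\HH_0^{-1})$ is the value at $0$ of the holomorphic function $D_L(\varsigma)/((-\lambda-\varsigma)(\lambda_0-\varsigma))$, so it tends to $|D'(0)|/\lambda$.

By the Jost-Pais formula (see \cite{GM}), $D(\varsigma)$ is the Wronskian of the solutions $f_\pm\sim e^{\mp kx}$, $x\to\pm\infty$, of $\HH f=\varsigma f$, divided by $2k$, where $k=\sqrt{\omega^2-\varsigma}$. At an eigenvalue, the derivative of this Wronskian has modulus $|\int f_+f_-|$. At $\varsigma=0$ we have $f_\pm=\mp\varphi'/(\omega A)$. Therefore $|D'(0)|=E/(2\omega^3A^2)$, and
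\[
\frac{\sqrt E}{2\pi\eps}\Big(\frac{\lambda}{|D'(0)|}\Big)^{1/2}e^{-E/\eps}=\frac{\sqrt{2\lambda}\,A\,\omega^{3/2}}{2\pi\eps}\,e^{-E/\eps}=[1+o(1)]\,\kappa_\eps\;.\qedhere
\]
\end{proof}

The covariance of $\zeta/\sqrt\eps$ has bounded norm and trace $O(L)$. So $\EE\exp(4C\rho\|\zeta\|_{L^2}^2/\eps)\le e^{CL}$ for small $\rho$. By H\"older's inequality, every event $\mathcal A\subset\{w(0)\in\cN\}$ that is invariant under spatial translations satisfies
\begin{equation}\label{eq:tail}
\QQ(\mathcal A)\le\Gamma e^{CL}\int_\R e^{0.6\lambda\theta^2/\eps}\,\PP(\mathcal A\,|\,\theta)^{3/4}\dd\theta\;.
\end{equation}
Here $\PP(\cdot\,|\,\theta)$ refers to $\zeta$, $p$ and the forward and backward noises.

\subsection{Paths of almost minimal cost}

Let $b'=b-\delta^{2/3}$ and $\Omega=\{\max u\le b'\}\cup\{d\le\rho/2\}$. Solutions of \eqref{eq:control} on $\T$ satisfy
\begin{equation}\label{eq:V}
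\frac{\mathrm d}{\mathrm dt}V(v,v_t)=-\gamma\|v_t\|_{L^2}^2+\langle h,v_t\rangle\le\frac1{4\gamma}\|h\|_{L^2}^2\;.
\end{equation}

\begin{lem}\label{lem:barrier}
\begin{enumerate}
\item If $\max u=b'$ and $V(u)\le E+\delta$, then $V(u)\ge E-C\delta$ and $d(u)\le\varrho(\delta)$. Here $C$ is independent of $\delta$, and $\varrho(\delta)\to0$ as $\delta\to0$.
\end{enumerate}
Now let $v$ solve \eqref{eq:control} on a time interval, with initial energy plus cost at most $E+\delta$.
\begin{enumerate}\setcounter{enumi}{1}
\item If $v$ stays in $\Omega$, then outside a bounded number of unit time intervals, either $\|v(t)\|_\infty\le\eta/4$ or $\max v(t)>b'$.
\item If $v$ starts with $\|v\|_\infty\le\eta$ and leaves $\Omega$, then there is a time interval during which $d(v)\le\rho/2$ and $\theta(v)$ passes from below $-c\rho$ to above $c\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We complete the square, in the manner of Bogomolny and Modica-Mortola. Since $U(u)\ge c_\delta u^2$ for $u\le b'$, we have $\min|u|=o(1)$. Place the maximum at $0$, and cut the ring at a point $x_1$ where $|u|$ is minimal. With $S(u)=\operatorname{sgn}(u)\sqrt{2U(u)}$, the energy in $[0,x_1]$ is
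\[
\frac12\int_0^{x_1}(u'+S(u))^2+\int_{u(x_1)}^{b'}S=\frac12\int_0^{x_1}(u'+S(u))^2+\frac E2-O(\delta)\;.
\]
The other arc is symmetric. Hence $V(u)\ge E-C\delta$ and $\int_0^{x_1}(u'+S(u))^2\le C\delta$.

Let $X$ be the inverse on $[0,\infty)$ of the droplet profile, so that $X'=-1/S$. As long as $u\ge\delta^{1/3}$ we have $S(u)\ge c\delta^{1/3}$, and therefore $|X(u(x))-x|\le X(b')+C\delta^{1/6}\sqrt x$. So $u\to\varphi$ uniformly on each $[-R,R]$ as $\delta\to0$. For large $R$, little energy is left outside $[-R,R]$. This energy bounds $\int|S(u)u'|$, so $|u|$ is small there.

(2) By \eqref{eq:V}, the energy never exceeds $E+\delta$. On $\Omega$ it is non-negative and controls the $H^1$ norm, by \eqref{eq:taylor} and the bound $U(u)\ge c_\delta u^2$. Hence $\iint(v_t^2+h^2)\le C$. Suppose that the claim fails. Then there are unit time intervals on which this integral tends to zero, containing points $(t_k,x_k)$ with $\max v(t_k)\le b'$ and $|v(t_k,x_k)|>\eta/4$. Centering at these points, we obtain in the limit a non-zero equilibrium in $H^1(\R)$ with maximum at most $b'<b$. There is none.

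(3) By (1), $\max v\ne b'$ whenever $d(v)\ge\rho/2$. So there is an interval $[t_1,t_2]$ on which $d(v)\le\rho/2$, with equality at both ends and $\max v(t_1)<b'<\max v(t_2)$. At either end, \eqref{eq:taylor} gives $|\theta|\ge c\rho$. Along the segment from $\varphi+\theta\psi+\zeta$ to $\varphi+\theta\psi$ we have $d\ge c\rho>\varrho(\delta)$, and $V\le E+\delta$ by convexity. By (1), the maximum never equals $b'$ on this segment. Since $\psi>0$, the number $\max(\varphi+\theta\psi)-b'$ has the sign of $\theta$. So $\theta<0$ at $t_1$ and $\theta>0$ at $t_2$.
\end{proof}

We now apply Lemma \ref{lem:gauss} to the solution of the linear equation with data of law $\mathfrak m_0$, taking $I=E+\delta/2$. It splits this solution into a controlled part and a remainder $r$ with $|r|\le\eps^{0.48}$. Then $v=w-r$ solves \eqref{eq:control}, and the additional control $F(w)-F(v)$ is $o(1)$ in $L^2([0,H]\times\T)$. On $\cB$, the initial energy of $v$ differs from its quadratic part by $o(1)$. By \eqref{eq:nu}, we obtain an event $\mathcal E$, with $\PP_\nu(\mathcal E^c)=o(\Gamma)$, on which
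\begin{equation}\label{eq:E}
\|w-v\|_\infty\le\eps^{0.48}\ \text{ on $[0,H]\times\T$, for some $v$ as in Lemma \ref{lem:barrier}.}
\end{equation}
Since $F$ is bounded, such $v$ are bounded in $C^{1/2}$. We choose $M$ so that \eqref{eq:E} implies $|w|\le M$.

The following lemma is proved in Section \ref{sec:lemmas}.

\begin{lem}\label{lem:hang}
The probability under $\PP_\nu$ that $\mathcal E$ holds and that $w$ stays in $\cN$ during some subinterval of $[0,H]$ of length $\Lambda^2$ is $o(\Gamma)$.
\end{lem}

\subsection{Counting the crossings}

Let $\theta_0$ be uniform on $[0,\eps]$ and independent of everything else. Expectations below include this variable. A \emph{crossing} is a time $t$ such that $w(t)\in\cN$ and $\theta(w(t))=\theta_0$. In $\cN$, the function $t\mapsto\theta(w(t))$ is $C^1$. Since $\langle\varphi,\psi'\rangle=0$, its derivative at a time when the center is $0$ is
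\[
\dot\theta=\langle p,\psi\rangle+O(d(w))\langle p,\psi_0\rangle\;.
\]
For almost every $\theta_0$, all crossings have $\dot\theta\ne0$. The area formula and stationarity give, for measurable $f\ge0$,
\begin{equation}\label{eq:rice}
\int\sum_{\text{crossings }t\in[0,H]}f(t,w(t+\cdot))\dd\QQ=\frac1\eps\int_0^H\!\!\int_{\{w(0)\in\cN,\ 0\le\theta\le\eps\}}f(t,w)\,|\dot\theta(0)|\dd\QQ\dd t\;.
\end{equation}

Consider a solution $w$ with data $(\varphi+\theta\psi+\zeta,p)$, where $0\le\theta\le\eps$. Let $Z$ solve the linear equation $\mathcal PZ=\sqrt{2\gamma\eps}\,\xi$ with data $(\theta\psi+\zeta,p)$. Note that $Z$ can be recovered from the path $w$. Set
\[
Y=\int_0^{2\Lambda^5}e^{-\mu t}\langle F'(\varphi)Z(t),\psi\rangle\dd t\;.
\]
We call the evolution \emph{regular} if $|Z|\le\eps^{0.48}$ on $[0,2\Lambda^5]\times\T$ and $|Y|\ge\eps^{0.51}$. The next lemma, also proved in Section \ref{sec:lemmas}, says that the sign of $Y$ then decides the fate of the droplet.

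\begin{lem}\label{lem:commit}
For a regular evolution there is a time $\tau\le C\Lambda$ such that $w\in\cN$ on $[0,\tau]$, $\operatorname{sgn}(Y)\,\theta(w(\tau))\ge c$, and there is no crossing in $[\tau,2\Lambda^5]$. Moreover, on $[\tau,2\Lambda^5]$ the following hold.
\begin{enumerate}
\item If $Y<0$, then $w\le b$, $\|w(t)\|_\infty\le\eta/2$ outside a set of times of bounded measure, and $w(t)\in\cB$ for $t\ge\Lambda^2$.
\item If $Y>0$, then $w$ never visits $\cB$, and it has a strong seed within distance $\Lambda$ of $(\tau,0)$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:ring}]
\textbf{Step 1.} We have $F'(\varphi)=\HH_0-\HH$ and $\lambda=\mu(\gamma+\mu)$. So $y=\langle Z_t+(\gamma+\mu)Z,\psi\rangle$ satisfies
\[
\mathrm dy=\big(\mu y-\langle F'(\varphi)Z,\psi\rangle\big)\mathrm dt+\sqrt{2\gamma\eps}\dd B
\]
for a standard Brownian motion $B$. Integrate this against $e^{-\mu t}$. The values of $Y$ for the forward and backward evolutions are then, up to $o(\sqrt\eps)$ in probability,
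\[
Y^\pm=\pm\langle p,\psi\rangle+\sqrt{2\gamma\eps}\int_0^\infty e^{-\mu t}\dd B^\pm\;.
\]
The two terms are independent Gaussian variables, with variances $\eps$ and $\eps\gamma/\mu$. With Lemma \ref{lem:gauss}, this shows that both evolutions are regular with probability $1-o(1)$, uniformly in $\theta\in[0,\eps]$. Gaussian integration by parts also gives
\begin{equation}\label{eq:transmission}
\EE\big[\langle p,\psi\rangle\mathbf 1_{Y^-<0}\big]=\frac{[1+o(1)]\,\eps}{\sqrt{2\pi\eps(1+\gamma/\mu)}}=[1+o(1)]\sqrt{\frac{\eps}{2\pi}}\,\frac{\mu}{\sqrt\lambda}\;.
\end{equation}

\textbf{Step 2.} Call a crossing $t\in[0,H]$ \emph{good} if $t\in[3\Lambda^4,H-\Lambda^2]$, the center of $w(t)$ lies in $[3H,L-3H]$, and the recentered forward and backward evolutions are regular. Let $\mathsf N_{\rm bad}$ count the other crossings in $[0,H]$. Let $\mathsf N$ be the sum of $\operatorname{sgn}\dot\theta$ over all crossings in $[0,H]$.

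Insert Lemma \ref{lem:laplace} into \eqref{eq:rice}. As in \eqref{eq:tail}, the region $\|\zeta\|_\infty>\eps^{0.4}$ contributes at most $\Gamma\exp(CL-c\eps^{-0.2})$. Elsewhere $J=1+o(1)$. Since $\kappa_\eps\sqrt\eps\asymp\Gamma$, Step 1 and the Cauchy-Schwarz inequality give
\begin{equation}\label{eq:bad}
\int\mathsf N_{\rm bad}\dd\QQ=o(\Gamma HL)\;.
\end{equation}
At a good crossing, Lemma \ref{lem:commit} applied backwards shows that $w(0)\in\cB$ if and only if $Y^-<0$. By \eqref{eq:nu}, \eqref{eq:rice}, \eqref{eq:transmission} and \eqref{eq:bad}, we conclude that
\begin{equation}\label{eq:flux}
\EE_\nu\mathsf N=[1+o(1)]\,HL\,\kappa_\eps\sqrt{\frac\eps{2\pi}}\,\frac\mu{\sqrt\lambda}=[1+o(1)]\,\Gamma HL\;.
\end{equation}

\textbf{Step 3.} Let $w(0)\in\cB$, and let $\mathcal E'$ be $\mathcal E$ minus the event of Lemma \ref{lem:hang}. There are three cases.

Suppose that there is a good crossing. Then $Y^-<0$, and Lemma \ref{lem:commit} describes the whole path on $[0,H]$. It shows that $\mathsf N=\mathbf 1_{Y^+>0}$. On $\mathcal E'$, it also shows that $w$ nucleates if $Y^+>0$ and persists if $Y^+<0$.

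Suppose that there is no crossing, so that $\mathsf N=0$. On $\mathcal E'$, Lemma \ref{lem:barrier}(3) shows that the path $v$ of \eqref{eq:E} stays in $\Omega$. Remove the exceptional intervals of Lemma \ref{lem:barrier}(2). On each of the boundedly many remaining intervals, by continuity, either $\|v\|_\infty\le\eta/4$ throughout or $d(v)\le\rho/2$ throughout. Intervals of the second kind have length at most $\Lambda^2$. Hence $w$ persists.

In the remaining case all crossings are bad, so $\mathsf N_{\rm bad}\ge\max(1,|\mathsf N|)$.

In every case, the indicators of ``$w$ nucleates'' and of ``$w$ does not persist'' differ from $\mathsf N$ by at most $2\mathsf N_{\rm bad}+\mathbf 1_{(\mathcal E')^c}$. The first two claims now follow from \eqref{eq:bad} and \eqref{eq:flux}.

\textbf{Step 4.} For zero data, the argument leading to \eqref{eq:E} gives a path $v$ of cost at most $3E/4+o(1)$, with probability at least $1-e^{-3E/(4\eps)}$. By \eqref{eq:V} and Lemma \ref{lem:barrier}(1), $\max v$ never reaches $b'$. By Lemma \ref{lem:barrier}(2), $w$ persists.
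\end{proof}

\section{Proofs of Lemmas \ref{lem:hang} and \ref{lem:commit}}\label{sec:lemmas}

\subsection{Proof of Lemma \ref{lem:hang}}

Define the event
\[
\mathcal A(x,T)=\{w(t)\in\cN\text{ and }d(w(t))\le8x\text{ for all }|t|\le T\}\;.
\]
We shall find a constant $T_0$ such that, if $\rho$ is small,
\begin{align}
\QQ\big(\mathcal A(x,T_0),\ d(w(0))\ge x\big)&\le\Gamma\exp(-\eps^{-0.1})\qquad\text{for }\eps^{0.4}/4\le x\le\rho,\label{eq:h1}\\
\QQ\big(\mathcal A(\eps^{0.4},\Lambda/\mu)\big)&\le\Gamma\eps^{0.2}\;.\label{eq:h2}
\end{align}

\textbf{Step 1.} These bounds imply the lemma. Suppose that $w$ stays in $\cN$ during an interval of length $\Lambda^2$. If $d(w)\le\eps^{0.4}$ on its middle third, then the event in \eqref{eq:h2} occurs around an integer time. Otherwise, start from a time of the middle third at which $d(w)>\eps^{0.4}$. Whenever possible, move by at most $T_0+1$ to a time at which $d(w)$ is more than twice as large. This stops after $O(\Lambda)$ moves, well inside the interval. On $\mathcal E$, the function $d(w)$ varies by at most $3\eps^{0.48}$ over a time $\eps$. So the event in \eqref{eq:h1} occurs around a time of $\eps\mathbb Z$, for some dyadic $x$. A union bound and \eqref{eq:nu} finish the proof.

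\textbf{Step 2.} Translate so that $w(0)=\varphi+\theta\psi+\zeta$. Set $\theta_1(t)=\langle w(t)-\varphi,\psi\rangle$ and $\theta_2(t)=\langle w(t)-\varphi,\psi_0\rangle$. Since $\psi$ and $\psi_0$ are bounded in $L^1$,
\begin{align*}
\ddot\theta_1+\gamma\dot\theta_1-\lambda\theta_1&=\sqrt{2\gamma\eps}\,\dot B_1+O(\|w-\varphi\|_\infty^2+e^{-cL}),\\
\ddot\theta_2+\gamma\dot\theta_2&=\sqrt{2\gamma\eps}\,\dot B_2+O(\|w-\varphi\|_\infty^2+e^{-cL})\;.
\end{align*}
The same equations hold backwards in time, with $-p$ and independent Brownian motions. Let $\Theta$ be the maximum on $[-T,T]$ of the modulus of the solution of the second equation without its error term. For $T\ge1$, we have $\PP(\Theta>y)\le C\exp(-cy^2/(\eps T))$.

Work on $\mathcal A(x,T)\cap\{\Theta\le Kx\}$, where $K\ge1$ and $TKx$ is small. While $w$ is close to $\varphi$, we have $\|w-\varphi\|_\infty\le C(d(w)+|\theta_2|)$. A continuity argument in the second equation then gives $|\theta_2|\le2Kx$ and $\|w-\varphi\|_\infty\le CKx$ on $[-T,T]$.

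The homogeneous solutions of the first equation with data $(1,0)$ and $(0,1)$ are
\[
f_0(t)=\frac{(\gamma+\mu)e^{\mu t}+\mu e^{-(\gamma+\mu)t}}{\gamma+2\mu},\qquad f_1(t)=\frac{e^{\mu t}-e^{-(\gamma+\mu)t}}{\gamma+2\mu}\;.
\]
In the sum $\theta_1(T)+\theta_1(-T)$ the initial momentum cancels. The sum is $O(x+K^2x^2)$, because a translation of $\varphi$ changes $\theta_1$ only to second order. Dividing by $2f_0(T)$, we obtain
\begin{equation}\label{eq:thin}
|\theta+\sqrt\eps\,\mathsf g|\le Cxe^{-\mu T}+CK^2x^2,
\end{equation}
where $\mathsf g$ is a centered Gaussian variable that depends only on the noises. Since $f_1(T-t)/f_0(T)\le e^{-\mu t}/(\gamma+\mu)$,
\[
\operatorname{Var}\mathsf g\le\frac{\gamma}{2\mu(\gamma+\mu)^2}<\frac1{2\lambda}\;.
\]

\textbf{Step 3.} We prove \eqref{eq:h1} using \eqref{eq:tail}. On the event in question, $|\theta|\le Cx$ and $|\theta|+\|\zeta\|_\infty\ge cx$. We choose in turn $c_1$ small, $T_0$ large, $K$ large and $\rho$ small, and distinguish three cases.
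\begin{itemize}
\item If $|\theta|\le c_1x$, then $\|\zeta\|_\infty\ge cx/2$. This has probability at most $e^{-c'x^2/\eps}$, with $c'$ independent of $c_1$.
\item The event $\Theta>Kx$ has probability at most $C\exp(-cK^2x^2/(\eps T_0))$.
\item If $|\theta|>c_1x$ and $\Theta\le Kx$, then the right side of \eqref{eq:thin} is at most $|\theta|/100$. This has probability at most $e^{-0.98\lambda\theta^2/\eps}$.
\end{itemize}
In each case the integrand in \eqref{eq:tail} is at most $Ce^{-cx^2/\eps}$. Since $x^2/\eps\ge\eps^{-0.2}/16$ and $L\le2\Lambda^6$, this gives \eqref{eq:h1}.

\textbf{Step 4.} For \eqref{eq:h2}, take $x=\eps^{0.4}$, $T=\Lambda/\mu$ and $K=\eps^{-0.01}$. By \eqref{eq:tail}, the part where $\Theta>Kx$ has measure at most $\Gamma\exp(C\eps^{-0.2}-c\eps^{-0.22}/\Lambda)$. On the rest, \eqref{eq:thin} gives $|\theta+\sqrt\eps\,\mathsf g|\le C\eps^{0.78}$, and $J\le2$. By Lemma \ref{lem:laplace}, its measure is at most
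\[
CL\kappa_\eps\,\eps^{0.78}\,\EE e^{0.6\lambda\mathsf g^2}\le CL\,\Gamma\eps^{0.28}\;.
\]
This proves \eqref{eq:h2}. \qed

\subsection{Proof of Lemma \ref{lem:commit}}

We use the following deterministic fact, which is proved at the end of this section.

\begin{lem}\label{lem:super}
Let $v$ solve \eqref{eq:control} on $\R_+\times\R$ with $h=0$ and data in $H^1\times L^2$. If the initial energy is less than $E$ and $\max v(0)>b$, then $|v-s|\le\eta/4$ on some rectangle $[t-R_0,t]\times[x-R_*,x+R_*]$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:commit}]
\textbf{Step 1.} The function $v=w-Z$ solves \eqref{eq:control} with data $(\varphi,0)$ and a control $F(w)-F(v)$ of cost $o(1)$. The difference $q=v-\varphi$ has zero data, and
\[
q_{tt}+\gamma q_t+\HH q=F'(\varphi)Z+O(q^2+Z^2+e^{-cL})\;.
\]
In $H^1\times L^2$, the linear flow has the eigenvector $(\psi,\mu\psi)$, with rate $\mu$ and coordinate $\langle q_t+(\gamma+\mu)q,\psi\rangle/(\gamma+2\mu)$. On the kernel of this coordinate, the flow is bounded up to time $2\Lambda^5$. Indeed, this is explicit for the modes $\psi$ and $\psi_0$, and on $\{\psi,\psi_0\}^\perp$ it follows from the decrease of the quadratic energy.

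Let $\alpha(t)=Ye^{\mu t}/(\gamma+2\mu)$, and let $\tau\le C\Lambda$ be the time at which $|\alpha|=\alpha_0$. As long as $\|q\|_{H^1}\le(\|\psi\|_{H^1}+1)|\alpha|+\eps^{0.46}$, the error term is $O(\alpha^2+\eps^{0.92})$ in $L^2$. Moreover, $\|F'(\varphi)Z\|_{L^2}\le C\eps^{0.48}$ and $\eps^{0.92}e^{\mu t}\le C\eps^{0.41}|\alpha|$. By Duhamel's formula and the definition of $Y$,
\begin{equation}\label{eq:unstable}
\|(q,q_t)-\alpha\,(\psi,\mu\psi)\|_{H^1\times L^2}\le C\alpha^2+\eps^{0.4}|\alpha|+\eps^{0.47}\;.
\end{equation}
For small $\alpha_0$ this improves on the assumed bound, so it holds on $[0,\tau]$.

Thus $w\in\cN$ on $[0,\tau]$. At time $\tau$, both $\theta(w)$ and $\max v-b$ have the sign of $Y$ and modulus at least $c\alpha_0$. Since $\mu^2-\lambda=-\gamma\mu$, the energy of $v$ at time $\tau$ is $E-\gamma\mu\alpha_0^2/2+O(\alpha_0^3)+o(1)$. By \eqref{eq:V},
\[
V(v,v_t)\le E-c\alpha_0^2\qquad\text{on }[\tau,2\Lambda^5]\;.
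\]
By \eqref{eq:taylor}, there is no crossing in this interval. By Lemma \ref{lem:barrier}(1), with $\delta\ll\alpha_0^2$, the number $\max v-b'$ keeps the sign of $Y$ there.

\textbf{Step 2.} Let $Y<0$. Then $\max v<b'$ after time $\tau$. By Lemma \ref{lem:barrier}(2), $\|v\|_\infty\le\eta/4$ outside a set of times of bounded measure. Applying \eqref{eq:gronwall} from time $\tau$ to the integral equation for $w$, we get
\[
\|w(t)\|_\infty\le C\big(\eps^{0.48}+e^{-\beta(t-\tau)/2}\big)\;.
\]
This proves (1).

\textbf{Step 3.} Let $Y>0$. Then $\max v>b'$, so $w\notin\cB$. Suppose that the required seed is absent along a sequence $\eps_k\to0$. A subsequence of $v(\tau+\cdot,\cdot)$ converges locally uniformly to an uncontrolled solution on $\R_+\times\R$, with data in $H^1\times L^2$ and value greater than $b$ at $(0,0)$. By \eqref{eq:unstable}, $U(v(\tau,x))\ge0$ for $|x|\ge1$. The initial energy of the limit is therefore less than $E$, by lower semicontinuity. Lemma \ref{lem:super} now gives $w$ a strong seed at bounded distance from $(\tau,0)$, which is a contradiction.
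\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:super}]
Write $V(t)$ for the energy, which is non-increasing, and $U^\pm$ for the positive and negative parts of $U$. Every $u\in H^1(\R)$ with $\max u\ge b$ satisfies
\begin{equation}\label{eq:MM}
\int\Big(\frac12u'^2+U^+(u)\Big)\ge\int|u'|\sqrt{2U^+(u)}\ge E\;.
\end{equation}
Hence $\max v(t)$ never equals $b$, and it stays above $b$. The data are small outside a compact set, and small data give small solutions. By the finite speed of propagation, $U(v)\ge0$ for $|x|\ge C+t$. So
\begin{equation}\label{eq:linear}
V(t)\ge-C(1+t)\;.
\end{equation}

Suppose that the conclusion fails. The function $v$ is bounded in $C^{1/2}$, and we define active points with a small $\vartheta\le\eta/4$ and $R_1=R_0+R_*+2$. For $t\ge R_2$, the number $\mathsf n(t)$ of active points in $\{t\}\times\mathbb Z$ satisfies
\[
\mathsf n(t)\le C_\vartheta\big(V(t-R_2)-V(t+R_2)\big)\;.
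\]
Near the other points, $v$ is within $\vartheta$ of an equilibrium with values in $[0,b]$, so $U^-(v)\le C\vartheta$. Suppose that $v(t,x)>b$ within distance $1$ of such a point. Then the equilibrium exceeds $b-\vartheta$ at $x$, so it is close to $\varphi(\cdot-x)$ on $[x-1,x+1]$, and $\int_{x-1}^{x+1}U^+(v)\ge c$. Summing over the integer points, we find
\[
\int U^-(v(t))\le C\vartheta\int U^+(v(t))+C\,\mathsf n(t)\;.
\]
With \eqref{eq:MM}, this gives $V(t)\ge(1-C\vartheta)E-C\,\mathsf n(t)$.

Fix $\vartheta$ such that $(1-C\vartheta)E>V(0)$. The function $f(t)=(1-C\vartheta)E-V(t)$ is positive and non-decreasing, and
\[
f(t-R_2)\le f(t)\le C\big(f(t+R_2)-f(t-R_2)\big)\;.
\]
It therefore grows exponentially, which contradicts \eqref{eq:linear}.
\end{proof}

\end{document}
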